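\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{lm}[dfn]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}

\title[A freeness threshold for mixed $q$-Gaussians]{An exact freeness threshold and a numerical invariant for mixed $q$-Gaussians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a tracial von Neumann algebra an exponent in $[2,\infty]$ which measures the failure of the Akemann--Ostrand property, and we compute it for all mixed $q_{ij}$-Gaussian algebras with $\sup|q_{ij}|<1$. Using the conjugate system of Miyagawa and Speicher, we also determine exactly when a variable without self-interaction splits off as a free factor, the critical case included. This solves the isomorphism problem for natural one-parameter families in infinitely many variables: they are free group factors up to an explicit critical value and pairwise non-isomorphic beyond it.
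\end{abstract}

\maketitle

\section{Introduction}

Let $Q=(q_{ij})$ be a real symmetric matrix with $\sup_{i,j}|q_{ij}|<1$. The mixed commutation relations
$$l_il_j^*-q_{ij}l_j^*l_i=\delta_{ij}$$
have a Fock representation \cite{BS94}, and the field operators $A_i=l_i+l_i^*$ generate a finite von Neumann algebra $\Gamma_Q$. It is a II$_1$ factor as soon as there are two variables \cite{SW18}. For $Q=0$ it is a free group factor, and for constant $q_{ij}=q$ it is the $q$-Gaussian algebra of M. Bo\.zejko and R. Speicher \cite{BS91}. The isomorphism problem asks how $\Gamma_Q$ depends on $Q$.

On the positive side, A. Guionnet and D. Shlyakhtenko \cite{GS14} obtained free group factors for finitely many variables and small constant $q$. B. Nelson and Q. Zeng \cite{NZ16,NZ18} extended this to small matrices $Q$, and to infinite matrices with rapidly decaying entries. A. Miyagawa and R. Speicher \cite{MS23} then constructed a Lipschitz conjugate system in finitely many variables without any smallness condition. On the negative side, for infinitely many variables and constant $q\neq0$ the algebra is not a free group factor, by M. Caspers \cite{Cas23}, who built on \cite{BCKW23}. In this case it even determines $q$, by C. Ding and Z. Yang \cite{DY26}. These results concern either very small or very large matrices, and they do not say where freeness is lost.

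In this paper we locate the transition exactly for a large class of infinite matrices, and we separate the algebras which lie beyond it. Our invariant is a number $p(M)\in[2,\infty]$, defined for every tracial von Neumann algebra $M$ in Section \ref{Exponent}. We call it the Akemann--Ostrand exponent. It can only decrease when we pass to a subalgebra, and it equals $2$ for free group factors.

For $Q=(q_{ij})_{i,j\in\mathbb{N}}$, a sequence $c=(c_j)_{j\in\mathbb N}$ is called a \emph{limit column} if there are $i_k\to\infty$ with $q_{i_kj}\to c_j$ for all $j$. Our main result is the following.

\begin{thm}\label{main}
Let $Q=(q_{ij})_{i,j\in\mathbb{N}}$ be real and symmetric with $\sup|q_{ij}|<1$.

1) With the convention $\inf\emptyset=\infty$, we have
$$p(\Gamma_Q)=\inf\Big\{p\geq2:\ \sum_j|c_j|^p\leq1\text{ for every limit column $c$ of $Q$}\Big\}.$$

2) Let $n\geq0$, and suppose that $q_{ii}=0$ and $\sum_{j<i}q_{ij}^2\leq1$ for all $i>n$. Then
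$$\Gamma_Q=W^*(A_1,\dots,A_n)*L(\mathbb{F}_\infty).$$
\end{thm}

The two parts meet at the same constant, and so they give necessary and sufficient conditions.

\begin{cor}\label{consequences}
The following statements hold.

1) Suppose that $q_{ii}=0$ for all $i$, and that for each $j$ the sequence $(|q_{ij}|)_{i>j}$ is non-decreasing, with limit $\gamma_j$. Then $\Gamma_Q\cong L(\mathbb F_\infty)$ if and only if $\sum_j\gamma_j^2\leq1$. Otherwise $\Gamma_Q$ does not embed into a free group factor.

2) For $n\geq2$ and $0\leq t<1$, let $M(n,t)$ be the algebra given by $q_{ij}=q_{ji}=t$ for $j\leq n<i$, all other entries being $0$. Then $M(n,t)\cong L(\mathbb F_\infty)$ for $t\leq n^{-1/2}$, and
$$p(M(n,t))=\frac{\log n}{\log(1/t)}\qquad\text{for } t\geq n^{-1/2}.$$
Hence $M(n,t)\cong M(n,t')$ if and only if $t=t'$ or $t,t'\leq n^{-1/2}$.

3) There are mixed $q$-Gaussian factors $N_p$, $2\leq p<\infty$, such that $N_p$ embeds into an amplification of $N_{p'}$ if and only if $p\leq p'$.

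4) Let $Q$ be a $d\times d$ matrix with $q_{dd}=0$, where $d<\infty$. Then $W^*(A_1,\dots,A_{d-1})$ is freely complemented in $\Gamma_Q$ if and only if $\sum_{j<d}q_{dj}^2\leq1$.

5) If $Q$ has zero diagonal and its non-zero entries form a forest on $2\leq d\leq\infty$ vertices, then $\Gamma_Q\cong L(\mathbb F_d)$, however close $\sup|q_{ij}|$ is to $1$.
\end{cor}

The isomorphisms do not come from free transport, and they do not use the isomorphism of the free group factors \cite{OAI26}. A variable with $q_{ii}=0$ is an operator-valued semicircular element \cite{Shl99} over the preceding ones, and we show that its bimodule is exactly the coarse one. The conjugate system of \cite{MS23} enters twice. Its existence shows that the bimodule contains the whole coarse bimodule. The rapid decay of its coefficients rules out a singular part at the critical value.

Several ingredients of the first part have predecessors. The Hilbert--Schmidt condition $q^2d<1$ appears in \cite{Shl04}. The failure of weak containment for $q^2d>1$ was shown in \cite{BCKW23} by means of \cite{Nou04}, and our lower bound refines that test. Schatten class estimates for Gaussian bimodules go back to \cite{Avs11}, and to \cite{JZ15} in the mixed case. Proposition \ref{finite} adapts the deformation argument of \cite{Pop07} and \cite{DP23}. The exponent itself combines N. Ozawa's form of the Akemann--Ostrand property \cite{Oza10} with the idea of $L^p$-integrable matrix coefficients from \cite{CHH88}.

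Our results do not decide the original problem of a constant $q$ in finitely many variables. The exponent equals $2$ for every finite matrix, and our isomorphisms need a vanishing diagonal. For a constant $q\neq0$ in infinitely many variables the exponent is $\infty$. This recovers \cite{Cas23}, but not \cite{DY26}.

The paper is organized as follows. Section \ref{Preliminaries} recalls mixed $q$-Gaussians, their conjugate system, and operator-valued semicircular elements. In Section \ref{OneVariable} we add one variable to a finite system and prove the second part of Theorem \ref{main}. In Section \ref{Exponent} we define the exponent and prove the first part. Section \ref{Consequences} contains the proof of Corollary \ref{consequences}.

\section{Preliminaries}\label{Preliminaries}

\subsection{Mixed $q$-Gaussian algebras}
Let $I$ be a countable index set, and fix $0<q<1$ with $|q_{ij}|\leq q$ for all $i,j\in I$. We write $I^*$ for the set of words in $I$. The Fock space $\F_I$ of \cite{BS94} is the closed span of linearly independent vectors $e_w$, $w\in I^*$, and the empty word gives the vacuum $\Omega$. For $u=u_1\cdots u_m$ we have
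$$\langle e_u,e_v\rangle=\sum_{\pi}\ \prod_{k<k',\ \pi(k)>\pi(k')}q_{u_ku_{k'}},$$
where $\pi$ runs over the bijections from the positions of $u$ to those of $v$ with $v_{\pi(k)}=u_k$. Thus two words are orthogonal unless they are rearrangements of each other. The left and right creation operators $l_i^*e_w=e_{iw}$ and $\rho_i^*e_w=e_{wi}$ have norm at most $(1-q)^{-1/2}$, and
$$l_ie_{w_1\cdots w_m}=\sum_{k=1}^m\delta_{iw_k}\,q_{iw_1}\cdots q_{iw_{k-1}}\,e_{w_1\cdots\check w_k\cdots w_m}.$$

For $J\subset I$ we put $\Gamma_J=W^*(A_j:j\in J)$, so that $\Gamma_I=\Gamma_Q$. The vacuum state $\tau$ is a faithful trace, and we identify $L^2(\Gamma_J)$ with $\F_J$. The conditional expectation $E_J$ onto $\Gamma_J$ is given by the projection $P_J$ onto $\F_J$. Right multiplication by $A_i$ is $\rho_i+\rho_i^*$.

For a sequence $c=(c_j)$ in $[-1,1]$ and a word $w$, put $c_w=c_{w_1}\cdots c_{w_m}$. The formula $\Xi_ce_w=c_we_w$ defines a self-adjoint contraction. We write $\Xi_i$ when $c$ is the column $(q_{ij})_j$. The formula for $l_i$ gives
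\begin{equation}\label{commutation}
l_i\rho_j^*=\rho_j^*l_i+\delta_{ij}\Xi_i,\qquad \Xi_i\rho_j^*=q_{ij}\rho_j^*\Xi_i,\qquad l_j\Xi_i=q_{ij}\Xi_il_j .
\end{equation}
If $J$ is finite and $\sum_{j\in J}|c_j|^p<1$, then
\begin{equation}\label{trace}
\Tr\,|\Xi_cP_J|^p=\sum_{w\in J^*}|c_w|^p=\Big(1-\sum_{j\in J}|c_j|^p\Big)^{-1}.
\end{equation}
For $i\notin J$ and $a\in\Gamma_J$, the vector $P_JA_iaA_i\Omega$ equals $l_i\rho_i^*a\Omega$. Hence
\begin{equation}\label{covariance}
E_J(A_iaA_i)=\Xi_i(a).
\end{equation}
We may adjoin a variable with any prescribed column. Therefore $\Xi_c$ is a normal, unital, completely positive and trace preserving map on $\Gamma_J$ whenever $\sup|c_j|<1$.

For a finite combination $\xi$ of words, let $W(\xi)$ be the polynomial in the $A_i$ with $W(\xi)\Omega=\xi$. We have $W(e_{jw})=A_jW(e_w)-W(l_je_w)$. By induction, a Wick word $W(e_w)$ of length $n$ is a linear combination of monomials, and the absolute values of the coefficients add up to at most $n!$. A monomial of degree $n$ is a combination of Wick words with the same bound. In both directions, the words which occur arise by deleting pairs of equal letters.

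Let $\F^{(m)}$ be the span of the words of length $m$, and put $C_q=\prod_{k\geq1}(1-q^k)^{-1}$. We use two facts from \cite{Boz99,Kro00,Nou04}. First, concatenation $\F^{(j)}\otimes\F^{(k)}\to\F^{(j+k)}$ has norm at most $C_q^{1/2}$. Second, let $R_j:\F^{(m)}\to\F^{(j)}\otimes\F^{(m-j)}$ be the adjoint of concatenation. Then the Wick formula reads
\begin{equation}\label{wick}
W(\xi)=\sum_{j=0}^m\sum_{s,t}\langle R_j\xi,f_s\otimes g_t\rangle\,l^*(f_s)\,l(g_t)\qquad(\xi\in\F^{(m)}).
\end{equation}
Here $(f_s)$ and $(g_t)$ are real orthonormal bases of $\F^{(j)}$ and $\F^{(m-j)}$, and $l^*(e_u)=l_{u_1}^*l_{u_2}^*\cdots$ and $l(e_v)=l_{v_1}l_{v_2}\cdots$ are extended linearly. In particular, $W(e_w)$ is a combination of operators $l^*(e_u)l(e_v)$ with $uv$ a rearrangement of $w$. The same holds for right multiplication by $W(e_w)$, with $\rho$ in place of $l$.

We need the following consequence, which is a form of the inequality in \cite{Nou04}.

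\begin{lm}\label{haagerup}
Let $I$ be finite, let $\xi_1,\dots,\xi_D\in\F^{(m)}$ be orthonormal, and put $a_k=W(\xi_k)$. Then
$$\|a_k\|\leq C_q^{3/2}(m+1),\qquad\Big\|\sum_k a_k\otimes(a_k^*)^{\op}\Big\|_{\min}\leq C_q^3(m+1)^2\sqrt D .$$
\end{lm}

\begin{proof}
Let $b_1,\dots,b_D$ be operators with $\|\sum t_kb_k\|\leq(\sum|t_k|^2)^{1/2}$ for all scalars $t_k$. By \eqref{wick}, $\sum a_k\otimes b_k$ is a sum of $m+1$ terms. Each is a product of the row $(l^*(f_s))_s$, a matrix $(\beta_{st})$ and the column $(l(g_t))_t$, where
$$\beta_{st}=\sum_k\langle R_j\xi_k,f_s\otimes g_t\rangle b_k .$$
The row is a concatenation map and the column is the adjoint of one, so both have norm at most $C_q^{1/2}$. Moreover $\sum_{s,t}\|\beta_{st}\|^2\leq\sum_k\|R_j\xi_k\|^2\leq C_qD$. Thus
$$\Big\|\sum_k a_k\otimes b_k\Big\|\leq C_q^{3/2}(m+1)\sqrt D.$$
The case $D=1$, $b_1=1$ is the first inequality, and it holds for every unit vector of $\F^{(m)}$. We may therefore take $b_k=(a_k^*)^{\op}/(C_q^{3/2}(m+1))$, which gives the second one.
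\end{proof}

\subsection{Conjugate systems}
Let $I$ be finite. A conjugate variable for $A_i$ is a self-adjoint vector $\xi_i$ with $\tau(\xi_iP)=\tau\otimes\tau(\partial_iP)$ for all polynomials $P$ in the $A_j$, where $\partial_i$ is the free difference quotient. By \cite[Corollary 4.7 and Remark 5.4]{MS23} it exists and equals
$$\xi_i=\sum_{w\in I^*}(-1)^{|w|}q(w)\,r_{iw}^*e_w,\qquad |q(w)|\leq q^{|w|(|w|+1)/2}.$$
Here $r_{iw}$ is a product of $|w|+1$ free right annihilation operators $r_j$. These are defined by $r_je_{vk}=\delta_{jk}e_v$ and $r_j\Omega=0$, and they are bounded. General Yang--Baxter twists are treated in \cite{Yang}.

The summand of $w$ has degree $2|w|+1$, and $\|e_w\|^2\leq|w|!$. The coefficient of a word of length $n$ is read off by applying $n$ of the operators $r_j$. We obtain the following statement, which is all we use.

\begin{thm}[\cite{MS23}]\label{conjugate}
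For finite $I$, each $A_i$ has a conjugate variable $\xi_i=\sum_v\alpha_ve_v$, and there is a constant $C$ with
$$\sum_{|v|=n}|\alpha_v|\leq C^n\,n!\,q^{n^2/8}\qquad(n\geq0).$$
\end{thm}

\subsection{Operator-valued semicircular elements}\label{semicircular}
We recall some facts from \cite{Shl99}; see also \cite[Section 3]{KV17}. Let $(B,\tau)$ be a tracial von Neumann algebra. Let $\cH$ be a $B$-bimodule with an antiunitary involution $\mathcal J$ such that $\mathcal J(a\zeta b)=b^*(\mathcal J\zeta)a^*$. There is a tracial von Neumann algebra $\Gamma(B,\cH,\mathcal J)$ whose $L^2$-space contains $\cH$. It is generated by $B$ and by self-adjoint operators $s(\zeta)$, one for each bounded vector $\zeta=\mathcal J\zeta$, and $s(\zeta)$ represents the vector $\zeta$. Each $s(\zeta)$ is a $B$-valued semicircular element. Its covariance $\eta:B\to B$ is given by $\tau(\eta(a)b)=\langle a\zeta b,\zeta\rangle$.

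If $B\zeta B$ spans a dense subspace of $\cH$, then $B$ and $s(\zeta)$ already generate $\Gamma(B,\cH,\mathcal J)$. Indeed, every other generator then lies in the $L^2$-space of $W^*(B,s(\zeta))$.

The coarse bimodule is $L^2(B\bar\otimes B^{\op})$, with $\mathcal J(a\otimes b^{\op})=b^*\otimes(a^*)^{\op}$. Its vector $1\otimes1$ has covariance $\tau(\cdot)1$. Hence $s(1\otimes1)$ is a standard semicircular element free from $B$, and the algebra is $B*L(\mathbb Z)$.

\section{Adding one variable}\label{OneVariable}

In this section $J$ is finite and $I=J\cup\{0\}$ with $q_{00}=0$. We put
$$B=\Gamma_J,\qquad x=A_0,\qquad c_j=q_{0j}.$$

\begin{thm}\label{split}
If $\sum_{j\in J}c_j^2\leq1$, then $\Gamma_I$ is generated by $B$ and a standard semicircular element which is free from $B$.
\end{thm}

We first identify $x$ as an operator-valued semicircular element.

\begin{lm}\label{xsemicircular}
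The operator $x$ is a $B$-valued semicircular element with covariance $\Xi_c$.
\end{lm}

\begin{proof}
We have $l_0l_0^*=1$ because $q_{00}=0$. For $j\in J$ we have $l_0l_j^*=c_jl_j^*l_0$ and $l_jl_0^*=c_jl_0^*l_j$. By the Wick formula, $l_0W(e_w)l_0^*=c_wW(e_w)$ for $w\in J^*$. Hence $l_0bl_0^*=\Xi_c(b)$ for all $b\in B$. Moreover $l_0P_J=0$, and $B$ commutes with $P_J$. These relations determine $E_J$ on all words in $B$ and $x=l_0+l_0^*$. They are the relations of the creation operator which defines a $B$-valued semicircular element with covariance $\Xi_c$.
\end{proof}

Let $\cH$ be the closed span of $BxB$ in $\F_I$. It is the closed span of the words which contain the letter $0$ exactly once. The algebraic tensor product $B\odot B^{\op}$ acts on $\cH$, and $x$ defines the state
$$\varphi(a\otimes b^{\op})=\langle axb,x\rangle=\tau(\Xi_c(a)b).$$
We put $\cA=B\otimes_{\min}B^{\op}$ and $\tilde\tau=\tau\otimes\tau$. For $0<r<1$ let $S_r=\Xi_{(r,\dots,r)}\otimes\id$, a unital completely positive map on $\cA$.

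\begin{lm}\label{kernel}
Suppose that $\sum c_j^2\leq1$. Then $\varphi$ extends to a state on $\cA$, and the following hold.

1) For $0<r<1$ we have $\varphi\circ S_r=\tilde\tau(h_r\,\cdot\,)$ with $h_r\geq0$ and $\|h_r\|_2^2\leq(1-r)^{-1}$.

2) There are $k\in\cA$ and a constant $C_0>0$ such that
$$\varphi(ky)=\tilde\tau(y)\quad(y\in\cA),\qquad\|S_r(k)-k\|\leq C_0(1-r)\quad(0<r<1).$$
\end{lm}

\begin{proof}
On $B\odot B^{\op}$, the functional $\varphi\circ S_r$ is the state attached to the column $rc$. By \eqref{trace}, $\Xi_{rc}$ is a Hilbert--Schmidt operator on $L^2(B)$, and the square of its Hilbert--Schmidt norm is at most $(1-r^2)^{-1}$. Hence this state has a density $h_r\in L^2(B\bar\otimes B^{\op})$ with the same bound. The density is positive by Kaplansky's density theorem. As $r\to1$ these states converge pointwise to $\varphi$ on $B\odot B^{\op}$, so $\varphi$ extends to $\cA$. This proves 1).

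Let $\eta$ be the projection onto $\cH$ of the conjugate variable $\xi_0$. If $a$ and $b$ are polynomials in the $A_j$ with $j\in J$, then $\partial_0(axb)=a\otimes b$. Therefore
\begin{equation}\label{eta}
\langle axb,\eta\rangle=\tau(a)\tau(b),
\end{equation}
and by continuity this holds for all $a,b\in B$.

The vector $\eta$ is the part of the series in Theorem \ref{conjugate} formed by the words with exactly one letter $0$. We expand each such word into monomials. Letters are deleted only in pairs, so each monomial has the form $axb$, where $a$ and $b$ are monomials in the $A_j$ with $j\in J$. Thus $\eta=\sum_nK_n\cdot x$. Here $K_n$ is a combination of tensors $a\otimes b^{\op}$ of monomials of total degree less than $n$, and the absolute values of its coefficients add up to at most $C^n(n!)^2q^{n^2/8}$.

Put $L=2(1-q)^{-1/2}$. A monomial of degree at most $n$ has norm at most $L^n$, and a Wick word of length at most $n$ has norm at most $n!L^n$. We expand a monomial $a$ of degree at most $n$ into Wick words and use $1-r^m\leq m(1-r)$. This gives
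$$\|\Xi_{(r,\dots,r)}(a)-a\|\leq(1-r)\,n\,(n!)^2L^n.$$
The factor $q^{n^2/8}$ dominates all powers of $n!$ and all exponentials. Hence $k=\sum_nK_n^*$ converges in $\cA$ and satisfies $\|S_r(k)-k\|\leq C_0(1-r)$. Finally, for $y\in B\odot B^{\op}$ we have
$$\varphi(ky)=\sum_n\langle y\cdot x,K_n\cdot x\rangle=\langle y\cdot x,\eta\rangle=\tilde\tau(y)$$
by \eqref{eta}. Both sides are continuous on $\cA$.
\end{proof}

\begin{prop}\label{density}
If $\sum c_j^2\leq1$, then $\varphi=\tilde\tau(h\,\cdot\,)$ for a positive injective $h\in L^1(B\bar\otimes B^{\op})$.
\end{prop}

\begin{proof}
The central support in $\cA^{**}$ of the representation $\cA\subset B\bar\otimes B^{\op}$ splits $\varphi$ into positive functionals
$$\varphi=\tilde\tau(h\,\cdot\,)+\varphi_s.$$
Here $h\in L^1(B\bar\otimes B^{\op})$ is positive and $\varphi_s$ is singular with respect to this representation. The functional $y\mapsto\varphi_s(ky)$ is singular as well. We compare normal and singular parts in the identity $\varphi(ky)=\tilde\tau(y)$ and find
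$$hk=1,\qquad\varphi_s(k)=0 .$$
The algebra $B\bar\otimes B^{\op}$ is finite, so $h$ is injective and $k=h^{-1}$ is positive and injective. Let $e_t$ be the spectral projection of $k$ for $[0,t]$. We have $e_t\leq t\,he_t$, and $e_t\downarrow0$ as $t\to0$. Since $h$ is integrable,
\begin{equation}\label{smallball}
\tilde\tau(e_t)\leq t\,\tilde\tau(he_t)=o(t)\qquad(t\to0).
\end{equation}

Suppose that $m=\varphi_s(1)>0$. The positive functional $\psi_r=\varphi_s\circ S_r$ has mass $m$ and is dominated by $\tilde\tau(h_r\,\cdot\,)$. So it extends to a normal functional on $B\bar\otimes B^{\op}$ with the same domination. By Lemma \ref{kernel},
$$\psi_r(k)=\varphi_s(S_r(k)-k)\leq C_0(1-r).$$
Take $t=2C_0(1-r)/m$. Then $\psi_r(1-e_t)\leq\psi_r(k)/t\leq m/2$, and therefore
$$\frac m2\leq\psi_r(e_t)\leq\|h_r\|_2\,\tilde\tau(e_t)^{1/2}\leq\Big(\frac{\tilde\tau(e_t)}{1-r}\Big)^{1/2}.$$
By \eqref{smallball} the right side tends to $0$ as $r\to1$. This contradiction shows that $\varphi_s=0$.
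\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Consider the vector $\zeta=h^{1/2}$ in the coarse bimodule. It is cyclic because $h$ is injective. On $B\odot B^{\op}$, the involution $\mathcal J$ is a conjugate linear $*$-automorphism. It satisfies $\varphi(\mathcal Jy)=\overline{\varphi(y)}$, since $x=x^*$, and the same identity holds for $\tilde\tau$. Hence $\mathcal Jh=h$ and $\mathcal J\zeta=\zeta$. Furthermore,
$$\langle a\zeta b,\zeta\rangle=\varphi(a\otimes b^{\op})=\tau(\Xi_c(a)b).$$
The map $\Xi_c$ is unital and trace preserving, so $\zeta$ is left and right bounded, and $s(\zeta)$ has covariance $\Xi_c$.

By Lemma \ref{xsemicircular}, the assignment $x\mapsto s(\zeta)$ extends the identity of $B$ to a trace preserving isomorphism $\Gamma_I\to W^*(B,s(\zeta))$. Both $\zeta$ and $1\otimes1$ are cyclic. By Section \ref{semicircular}, we conclude that $W^*(B,s(\zeta))=W^*(B,s(1\otimes1))$.
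\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 2)]
For $i>n$ we apply Theorem \ref{split} with $J=\{1,\dots,i-1\}$. It gives a standard semicircular element $s_i$, free from $\Gamma_J$, with $W^*(A_1,\dots,A_i)=W^*(\Gamma_J,s_i)$. Thus $W^*(A_1,\dots,A_n)$, $s_{n+1}$, $s_{n+2},\dots$ are free, and together they generate $\Gamma_Q$.
\end{proof}

\begin{rem}
If $\sum c_j^2<1$, then $\varphi$ itself has a square integrable density by \eqref{trace}. In this case only the existence of the conjugate variable is needed. At the critical value there is no such density, and the limit $r\to1$ alone gives only weak containment in the coarse bimodule, which is not enough for the proof above.
\end{rem}

\section{The Akemann--Ostrand exponent}\label{Exponent}

\subsection{Definition and a norm estimate}
Let $(M,\tau)$ be a tracial von Neumann algebra. A finite family $a=(a_k)$ in $M$ acts on every $M$-bimodule by
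$$T_a\zeta=\sum_ka_k\zeta a_k^*.$$
We put
$$\lambda(a)=\Big\|\sum_ka_k\otimes(a_k^*)^{\op}\Big\|_{\min},\qquad\mu(a)=\max\Big\{\Big\|\sum_ka_k^*a_k\Big\|,\Big\|\sum_ka_ka_k^*\Big\|\Big\}.$$
So $\lambda(a)$ is the norm of $T_a$ on the coarse bimodule. By the Cauchy--Schwarz inequality, $\|T_a\|\leq\mu(a)$ on every bimodule. In particular $\lambda(a)\leq\mu(a)$, and
$$\kappa_p(a)=\lambda(a)^{2/p}\mu(a)^{1-2/p}$$
is non-decreasing in $p\in[2,\infty]$. By a \emph{null sequence} we mean a sequence $(z_m)$ in $M$ which is bounded in operator norm and converges weakly to $0$.

\begin{dfn}
We say that $M$ has property $\mathrm{AO}_p$ if
\begin{equation}\label{AO}
\limsup_m|\langle T_az_m,z_m\rangle|\leq\kappa_p(a)\,\limsup_m\|z_m\|_2^2
\end{equation}
for all finite families $a$ and all null sequences $(z_m)$. The \emph{Akemann--Ostrand exponent} $p(M)$ is the infimum of the $p\in[2,\infty]$ for which $M$ has $\mathrm{AO}_p$.
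\end{dfn}

Property $\mathrm{AO}_\infty$ always holds, and $p(M)$ is invariant under trace preserving isomorphisms. Let $N$ be a von Neumann subalgebra of a corner of $M$, with the normalized trace. For a family in $N$, the numbers $\lambda(a)$ and $\mu(a)$ are the same in $N$ and in $M$. Normalizing the trace changes both sides of \eqref{AO} by the same factor. Therefore
\begin{equation}\label{monotone}
p(N)\leq p(M).
\end{equation}

We will use the following elementary bound. If $a$ and $a'$ are families with the same index set and $\|a_k'\|\leq\|a_k\|$, then
\begin{equation}\label{perturb}
|\langle T_az,z\rangle-\langle T_{a'}z,z\rangle|\leq2\|z\|^2\sum_k\|a_k\|\,\|a_k-a_k'\|_2\qquad(z\in M).
\end{equation}

For an inclusion $B\subset M$ and $z\in M$, let $\Phi_z$ be the operator $b\mapsto E_B(z^*bz)$ on $L^2(B)$. We denote the Schatten class by $\mathcal S_p$.

\begin{lm}\label{holder}
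Let $2\leq p<\infty$. Let $\cK\subset L^2(M)$ be a $B$-subbimodule which is the closed span of elements $z\in M$ with $\Phi_z\in\mathcal S_p$. Then $\|T_a|_{\cK}\|\leq\kappa_p(a)$ for every finite family $a$ in $B$.
\end{lm}

\begin{proof}
Let $b$ be a finite family in $B$, and let $R=\sum_k\langle\,\cdot\,,b_k\rangle b_k$, a positive operator of finite rank on $L^2(B)$. Then
$$\langle T_bz,z\rangle=\sum_k\langle\Phi_zb_k,b_k\rangle=\Tr(\Phi_zR).$$
We have $\|R\|_{\mathcal S_1}=\sum\|b_k\|_2^2\leq\mu(b)$. We also have
$$\|R\|_{\mathcal S_2}^2=\sum_{k,k'}|\tau(b_{k'}^*b_k)|^2=\Big\|\sum_kb_k\otimes(b_k^*)^{\op}\Big\|_2^2\leq\lambda(b)^2.$$
The exponent $p'$ conjugate to $p$ satisfies $1/p'=(1-2/p)+(2/p)/2$. So H\"older's inequality gives $\|R\|_{\mathcal S_{p'}}\leq\kappa_p(b)$, and hence
$$|\langle T_bz,z\rangle|\leq\|\Phi_z\|_{\mathcal S_p}\,\kappa_p(b).$$

Now $T_a^*=T_{a^*}$, and $T_aT_{a'}=T_{aa'}$, where $aa'$ is the family of all products. Both $\lambda$ and $\mu$ are submultiplicative and invariant under $a\mapsto a^*$. Thus
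$$\langle(T_a^*T_a)^nz,z\rangle\leq\|\Phi_z\|_{\mathcal S_p}\,\kappa_p(a)^{2n}\qquad\text{for all }n.$$
It follows that the spectral projection of $T_a^*T_a$ for $(\kappa_p(a)^2,\infty)$ annihilates $z$. Since these $z$ span $\cK$, the projection vanishes on $\cK$.
\end{proof}

\subsection{The upper bound}
We return to mixed $q$-Gaussians.

\begin{lm}\label{schatten}
Let $J\subset I$ be finite and $B=\Gamma_J$. Let $w$ be a word whose letters outside $J$, listed with multiplicity, are $i_1,\dots,i_k$. Put $c_j=q_{i_1j}\cdots q_{i_kj}$. If $\sum_{j\in J}|c_j|^p<1$, then $\Phi_{W(e_w)}\in\mathcal S_p$.
\end{lm}

\begin{proof}
We apply the Wick formula to left multiplication by $W(e_w)^*$ and to right multiplication by $W(e_w)$. This writes $\Phi_{W(e_w)}$ as a finite combination of operators
$$P_J\,l^*(e_u)\,l(e_v)\,\rho^*(e_{u'})\,\rho(e_{v'})\,P_J,$$
where $uv$ and $u'v'$ are rearrangements of $w$. Creation and annihilation operators with index in $J$ commute with $P_J$. For $i\notin J$ we have
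$$P_Jl_i^*=P_J\rho_i^*=0,\qquad l_iP_J=\rho_iP_J=0.$$
So in a non-zero term $u$ and $v'$ are words in $J$, while $v$ and $u'$ both contain all of $i_1,\dots,i_k$.

By \eqref{commutation}, $l(e_v)\rho^*(e_{u'})$ is a finite combination of operators
$$\rho^*(e_{u''})\,\Xi_{j_1}\cdots\Xi_{j_s}\,l(e_{v''}),$$
where $u''$ and $v''$ are obtained by deleting the letters $j_1,\dots,j_s$ from $u'$ and from $v$. The resulting term vanishes unless $u''$ and $v''$ are words in $J$. In that case all of $i_1,\dots,i_k$ occur among $j_1,\dots,j_s$. Hence each non-zero term is a product of bounded operators with one factor $\Xi_{i_1}\cdots\Xi_{i_k}P_J=\Xi_cP_J$. This factor is in $\mathcal S_p$ by \eqref{trace}.
\end{proof}

\begin{prop}\label{finite}
If $I$ is finite, then $\Gamma_I$ has $\mathrm{AO}_2$.
\end{prop}

\begin{proof}
We double the index set to $\tilde I=I\times\{0,1\}$, with coefficients $q_{(i,\epsilon)(j,\epsilon')}=q_{ij}$, and we identify $I$ with $I\times\{0\}$. Choose $k$ with $|I|q^{2k}<1$. Let $\cK\subset\F_{\tilde I}$ be the closed span of the words with at least $k$ letters in $I\times\{1\}$. This is a $\Gamma_I$-bimodule. By Lemmas \ref{schatten} and \ref{holder} with $p=2$, we have $\|T_a|_\cK\|\leq\lambda(a)$ for all families $a$ in $\Gamma_I$.

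The degree $n$ part of $\F_{\tilde I}$ is $(\mathbb C^I)^{\otimes n}\otimes(\mathbb C^2)^{\otimes n}$ as a vector space. Rotations of $\mathbb C^2$ preserve its inner product. So there are trace preserving embeddings $\alpha_t:\Gamma_I\to\Gamma_{\tilde I}$ with
$$\alpha_t(A_i)=\cos t\,A_{(i,0)}+\sin t\,A_{(i,1)}.$$
They send a vector $\xi$ of degree $n$ to $\xi\otimes(\cos t,\sin t)^{\otimes n}$. In particular $\|\alpha_t(b)-b\|_2\to0$ as $t\to0$, for every $b\in\Gamma_I$. If $\theta\in(\mathbb C^2)^{\otimes n}$ is a symmetric tensor, then $\|\xi\otimes\theta\|=\|\xi\|\,\|\theta\|$. Writing $z^{(n)}$ for the degree $n$ part of $z$, we obtain
$$\|(1-P_\cK)\alpha_t(z)\|_2^2=\sum_n\|z^{(n)}\|_2^2\sum_{j<k}\binom nj(\sin t)^{2j}(\cos t)^{2(n-j)}.$$

Fix $0<t<\pi/2$. The inner sum is at most $1$ and tends to $0$ as $n\to\infty$. For a null sequence $(z_m)$ we have $z_m^{(n)}\to0$ for each $n$, because $\F^{(n)}$ has finite dimension. Thus $\|(1-P_\cK)\alpha_t(z_m)\|_2\to0$. Now
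$$\langle T_az_m,z_m\rangle=\langle T_{\alpha_t(a)}\alpha_t(z_m),\alpha_t(z_m)\rangle.$$
We replace $\alpha_t(a)$ by $a$, using \eqref{perturb}, and get
$$\limsup_m|\langle T_az_m,z_m\rangle|\leq\lambda(a)\limsup_m\|z_m\|_2^2+2\sup_m\|z_m\|^2\sum_j\|a_j\|\,\|\alpha_t(a_j)-a_j\|_2 .$$
It remains to let $t\to0$.
\end{proof}

\begin{prop}\label{upper}
Let $I=\mathbb N$ and $p_0\geq2$. Suppose that $\sum_j|c_j|^{p_0}\leq1$ for every limit column $c$ of $Q$. Then $\Gamma_Q$ has $\mathrm{AO}_p$ for every $p>p_0$.
\end{prop}

\begin{proof}
Write $\Gamma_n$ and $E_n$ for the algebra and the expectation attached to $\{1,\dots,n\}$. Let $(z_m)$ be a null sequence and $a$ a finite family. By complete positivity, $\lambda(E_n(a))\leq\lambda(a)$ and $\mu(E_n(a))\leq\mu(a)$. Also $E_n(a_k)\to a_k$ in $L^2$. By \eqref{perturb}, it suffices to prove \eqref{AO} for a family $a$ in some $\Gamma_n$.

Every limit column satisfies $\sum_j|c_j|^p\leq q^{p-p_0}<1$. By compactness, there is $N\geq n$ with
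$$\sum_{j\leq n}|q_{ij}|^p<1\qquad\text{for all }i>N.$$
The $\Gamma_n$-bimodule $\cK=L^2(\Gamma_Q)\ominus L^2(\Gamma_N)$ is spanned by words containing a letter $i>N$. For such a word, the sequence $c$ of Lemma \ref{schatten}, taken with $J=\{1,\dots,n\}$, satisfies $|c_j|\leq|q_{ij}|$. Hence $\|T_a|_\cK\|\leq\kappa_p(a)$ by Lemma \ref{holder}.

Put $y_m=E_N(z_m)$, a null sequence in $\Gamma_N$. The operator $T_a$ preserves $L^2(\Gamma_N)$ and $\cK$, so
$$|\langle T_az_m,z_m\rangle|\leq|\langle T_ay_m,y_m\rangle|+\kappa_p(a)\|z_m-y_m\|_2^2 .$$
We pass to a subsequence along which the left side tends to its upper limit and both $\|y_m\|_2$ and $\|z_m-y_m\|_2$ converge. By Proposition \ref{finite}, the first term on the right is asymptotically at most $\lambda(a)\|y_m\|_2^2$. Since $\lambda(a)\leq\kappa_p(a)$ and $\|y_m\|_2^2+\|z_m-y_m\|_2^2=\|z_m\|_2^2$, we obtain \eqref{AO}.
\end{proof}

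\begin{rem}\label{amplification}
The last two proofs apply equally to $M_r(\mathbb C)\otimes\Gamma_Q$. One tensors all algebras and bimodules with $M_r(\mathbb C)$. The operators of Lemma \ref{schatten} are then tensored with operators on the finite dimensional space $L^2(M_r(\mathbb C))$, so they remain in $\mathcal S_p$. By \eqref{monotone}, the upper bound holds for every amplification of $\Gamma_Q$.
\end{rem}

\subsection{The lower bound}
We test \eqref{AO} on the words in which each letter has a prescribed frequency.

\begin{lm}\label{lower}
Let $J$ be finite, $c\in[-1,1]^J$ and $2\leq p<\infty$. Suppose that
$$\Big|\sum_k\langle\Xi_ca_k,a_k\rangle\Big|\leq\kappa_p(a)$$
for every finite family $a$ in $\Gamma_J$. Then $\sum_{j\in J}|c_j|^p\leq1$.
\end{lm}

\begin{proof}
Put $Z=\sum_j|c_j|^p$. We may assume that $Z>0$, and we put $\nu_j=|c_j|^p/Z$. Letters with $c_j=0$ will not be used. For each $m$, choose integers $m_j\geq0$ with $\sum m_j=m$, in such a way that $m_j/m\to\nu_j$.

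The words which contain each letter $j$ exactly $m_j$ times span a space of dimension $D=m!/\prod_jm_j!$. On this space $\Xi_c$ is the scalar $\prod_jc_j^{m_j}$. Let $a$ consist of the Wick products of an orthonormal basis of this space. By Lemma \ref{haagerup},
$$\lambda(a)\leq C_q^3(m+1)^2\sqrt D,\qquad\mu(a)\leq C_q^3(m+1)^2D .$$
The hypothesis therefore gives
$$D\prod_j|c_j|^{m_j}\leq C_q^3(m+1)^2D^{1-1/p}.$$
By Stirling's formula, $m^{-1}\log D\to-\sum_j\nu_j\log\nu_j$. We take logarithms, multiply by $p/m$ and let $m\to\infty$. The result is
$$\sum_j\nu_j\log|c_j|^p-\sum_j\nu_j\log\nu_j\leq0,$$
and the left side equals $\log Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1)]
Proposition \ref{upper} shows that $p(\Gamma_Q)$ is at most the infimum in the theorem.

Conversely, suppose that $\Gamma_Q$ has $\mathrm{AO}_p$ with $p<\infty$. Let $c$ be a limit column, obtained along distinct indices $i_m\to\infty$. The variables $A_{i_m}$ are uniformly bounded and orthonormal, so they form a null sequence. Let $J$ be finite and let $a$ be a finite family in $\Gamma_J$. By \eqref{covariance}, for large $m$,
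$$\langle T_aA_{i_m},A_{i_m}\rangle=\sum_k\langle\Xi_{i_m}a_k,a_k\rangle .$$
The contractions $\Xi_{i_m}$ converge strongly to $\Xi_c$ on $\F_J$. So \eqref{AO} yields the hypothesis of Lemma \ref{lower}, and $\sum_{j\in J}|c_j|^p\leq1$. As $J$ is arbitrary, $\sum_j|c_j|^p\leq1$.
\end{proof}

\section{Consequences for the isomorphism problem}\label{Consequences}

Taking $Q=0$ in Theorem \ref{main}, we see that $p(L(\mathbb F_\infty))=2$. By \eqref{monotone}, every von Neumann subalgebra of a free group factor has exponent $2$. Isomorphisms and embeddings of II$_1$ factors automatically preserve the trace.

\begin{proof}[Proof of Corollary \ref{consequences}]
1) If $\sum_j\gamma_j^2\leq1$, then $\sum_{j<i}q_{ij}^2\leq1$ for all $i$. Part 2) of Theorem \ref{main}, with $n=0$, gives $\Gamma_Q\cong L(\mathbb F_\infty)$. Otherwise some finite partial sum of $\sum\gamma_j^2$ exceeds $1$, and the same is true of $\sum\gamma_j^p$ for $p$ slightly larger than $2$. Limit columns exist by compactness, and each of them satisfies $|c_j|=\gamma_j$. Hence $p(\Gamma_Q)>2$.

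2) This matrix satisfies the assumptions of 1). Its only limit column has $n$ entries equal to $t$, and all its other entries are $0$. So $M(n,t)\cong L(\mathbb F_\infty)$ if $nt^2\leq1$. For $t\geq n^{-1/2}$ the exponent is the solution of $nt^p=1$. It equals $2$ at $t=n^{-1/2}$ and is strictly increasing in $t$, which gives the classification.

3) For each rational $s\in[2,p]$ take the matrix of $M(2,2^{-1/s})$. Let $N_p$ be the algebra of the direct sum of these matrices, whose entries are bounded by $2^{-1/p}<1$. Every sequence of distinct indices has a subsequence which either stays in one block or visits distinct blocks. Hence each limit column is either a limit column of one block or zero, and $p(N_p)=p$.

If $p\leq p'$, then $N_p\subset N_{p'}$ by construction. Conversely, every amplification of $N_{p'}$ has exponent at most $p'$ by Remark \ref{amplification}. By \eqref{monotone}, it can contain $N_p$ only if $p\leq p'$.

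4) Put $B=W^*(A_1,\dots,A_{d-1})$. Sufficiency is Theorem \ref{split}. If $B$ is freely complemented, then $L^2(\Gamma_Q)\ominus L^2(B)$ is a multiple of the coarse $B$-bimodule. It contains the unit vector $A_d$, so $|\langle T_aA_d,A_d\rangle|\leq\lambda(a)$ for every family $a$ in $B$. By \eqref{covariance} and Lemma \ref{lower} with $p=2$, we get $\sum_{j<d}q_{dj}^2\leq1$.

5) Choose a root in each tree, and enumerate the vertices so that each vertex comes after its parent. Then each vertex has at most one earlier neighbour, so $\sum_{j<i}q_{ij}^2<1$ for all $i$. Repeated use of Theorem \ref{split} gives $d$ free semicircular generators.
\end{proof}

\begin{rem}
The finite part of the system may be arbitrary in Theorem \ref{main}. For example, start with $n$ ordinary $q$-Gaussians, for any $-1<q<1$. Adjoin infinitely many variables with $q_{ij}=0$ among themselves and $q_{ij}=t$ with each of the first $n$. If $nt^2\leq1$, the result is the free product of the $q$-Gaussian algebra with $L(\mathbb F_\infty)$. If $nt^2>1$, its exponent is $\log n/\log(1/|t|)>2$, and it does not embed into that free product. So the threshold does not depend on $q$.
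\end{rem}

\end{document}
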